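# On the Sobolev regularity of the rotation number

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rotation number of a smooth one-parameter family of circle diffeomorphisms is known to have bounded variation if the family is monotone or generic. We show that neither assumption is needed. For every family of class $C^{1,1}$ whose members are uniformly $C^{2,\alpha}$, the rotation number is absolutely continuous and lies in $W^{1,r}$ for all $1\le r<2$, with uniform bounds. The range of $r$ is optimal, and so is the regularity required in the parameter. We also prove that the map from families to rotation numbers is continuous from the $C^2$ to the $W^{1,r}$ topology on bounded sets of families.

## 1. Introduction

Consider a family of orientation preserving circle diffeomorphisms, given by lifts
$$f_t=F(t,\cdot):\mathbb R\to\mathbb R,\qquad f_t(x+1)=f_t(x)+1,$$
where $t$ ranges over a compact interval $I$. Its rotation number
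$$\rho(t)=\lim_{n\to\infty}\frac{f_t^n(x)-x}{n}$$
is continuous in $t$. Even for analytic $F$, it is typically a devil's staircase with a square root singularity at each end of each step. How much regularity does $\rho$ inherit from $F$?

Most of what is known concerns monotone families such as $f_t=f+t$, whose study goes back to Arnold [1]. For these, Herman [8] proved that $\rho$ is absolutely continuous if $f$ is sufficiently smooth. Graczyk [7] showed that $\rho$ is $1/2$-Hölder for strictly monotone $C^2$ families, and Lang [11] recently proved that this exponent is generically optimal. See also [12, 14] for the behavior at irrational values.

Without monotonicity, $\rho$ is log-Hölder by a theorem of Gorodetski and Kleptsyn [6], and Brunovský [2] obtained bounded variation for generic families. A general smooth family, however, may be tangent to infinitely many Arnold tongues and may cross each of them infinitely often. To our knowledge, it has remained open whether the rotation number of *every* smooth family has bounded variation. Nor do we know of any result on the integrability of $\rho'$ beyond $L^1$, even for the Arnold family $x+t+b\sin 2\pi x$.

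In this paper, we answer the first question affirmatively and determine the exact range of integrability. We also show that $\rho'$ depends continuously on the family.

### 1.1. The main results

Let $K\ge1$ and $0<\alpha\le1$. We denote by $\mathcal F(I,K,\alpha)$ the set of families $F\in C^{1,1}(I\times\mathbb R)$ such that each $f_t$ is $C^2$ and
$$Df_t\ge \frac1K,\qquad |\partial^\kappa F|\le K\quad(1\le|\kappa|\le2),\qquad |D^2f_t(x)-D^2f_t(y)|\le K|x-y|^\alpha. \tag{1.1}$$
Here $D=\partial_x$. Every $C^3$ family belongs to such a set.

**Theorem 1.1.** *Let $F\in\mathcal F(I,K,\alpha)$. Then $\rho$ is absolutely continuous and, for all $1\le r<2$,*
$$\int_I|\rho'|^r\,dt\le \exp\Big(C\log^2\frac{3}{2-r}\Big),$$
*where $C=C(|I|,K,\alpha)$. In particular, $\rho$ has bounded variation.*

**Theorem 1.2.** *Let $F,F_k\in\mathcal F(I,K,\alpha)$ be of class $C^2$, with rotation numbers $\rho,\rho_k$. If $\|F_k-F\|_{C^2}\to0$, then*
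$$\|\rho_k-\rho\|_{W^{1,r}(I)}\to0\quad\text{ as }k\to\infty,$$
*for all $1\le r<2$.*

Taking $r=1$, we see that the total variation of $\rho$ and the length of its graph depend continuously on the family. Theorem 1.1 has the following consequences.

**Corollary 1.3.** *Let $F\in\mathcal F(I,K,\alpha)$.*

1. *The family takes almost every rotation number only finitely often, and $\int_{\mathbb R}\#\rho^{-1}(\xi)\,d\xi\le C$.*
2. *For $\Lambda\ge16$, we have $|\{|\rho'|>\Lambda\}|\le\Lambda^{-2}\exp(C(\log\log\Lambda)^2)$.*
3. *For $\varepsilon>0$ and Borel sets $A\subseteq\rho(I)$, we have $|\rho^{-1}(A)|\ge c_\varepsilon|A|^{2+\varepsilon}$.*

*The constants depend only on $|I|,K,\alpha$ and, in (3), on $\varepsilon$.*

Applied to the Diophantine numbers in $\rho(I)$, part (3) gives a quantitative form of Herman's theorem [8] that the linearizable parameters have positive measure if $\rho$ is not constant.

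**Remark 1.4.** Theorem 1.1 fails for $r=2$, even for analytic families. Bounded variation fails if the dependence on $t$ is only $C^{1,\beta}$ for all $\beta<1$. See Section 7. We do not know whether the last condition in (1.1), or the exponential factor in Corollary 1.3(2), can be removed.

### 1.2. A multiparameter version

**Theorem 1.5.** *Let $Q\subseteq\mathbb R^m$ be a bounded open box and $1\le r<2$. The rotation number of every $C^3$ family of circle diffeomorphisms over $\overline Q$ belongs to $W^{1,r}(Q)$. The resulting map from $C^3$ families to $W^{1,r}(Q)$ is continuous.*

### 1.3. Outline of the proofs

Let $\rho(t)$ be irrational, with convergents $p_n/q_n$. We introduce a number $\sigma_n(t)$ that measures how fast orbits of length $q_n$ move with the parameter. It controls $\rho$ on an interval $J_n(t)$ around $t$.

Along a stretch of moderate partial quotients, however long, $\sigma_n$ grows by at most a constant factor. A large partial quotient means that $f_t^{q_n}$ has a narrow bottleneck, and there $\sigma_n$ may grow by an arbitrary factor. An inequality of Glaeser type bounds this factor in $L^r$, for $r<2$. The bound is exponentially small in $n$, because the nonlinearity of $f_t^{q_n}$ is. Summing over $n$ yields an $L^r$ majorant of $|\rho'|$.

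For Theorem 1.2 we use the scheme by which Parusiński and Rainer [13] prove Sobolev continuity for roots of polynomials. The derivatives are controlled pointwise on a regular set and are small in the mean on a degenerate set, and uniform integrability joins the two statements. Here the degenerate set is $\{\rho\in\mathbb Q\}$. We treat it by a parameter dependent change of coordinates that stops the motion of the parabolic points.

### 1.4. Organization of the paper

Section 2 contains the estimates for a single diffeomorphism, and Section 3 those for the numbers $\sigma_n$. Theorems 1.1 and 1.2 are proved in Sections 4 and 5. The remaining statements follow in Section 6, and Section 7 discusses optimality.

**Notation.** Positive constants $c,C$ depend only on $|I|,K,\alpha$ and may change from line to line. We write $u\asymp v$ if $cv\le u\le Cv$. If $J$ is an interval, then $kJ$ is the concentric interval that is $k$ times as long.

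## 2. Diffeomorphisms with irrational rotation number

In this section, $f$ is a single lift that satisfies the bounds on the $x$-derivatives in (1.1). Its rotation number $\rho=[a_0;a_1,a_2,\dots]$ is irrational.

### 2.1. Denjoy's theory

Let $p_n/q_n$ be the convergents of $\rho$, with $(p_{-1},q_{-1})=(1,0)$, and let $\beta_n=(-1)^n(q_n\rho-p_n)>0$. Recall that
$$q_{n+1}=a_{n+1}q_n+q_{n-1},\qquad \beta_{n-1}=a_{n+1}\beta_n+\beta_{n+1},\qquad \beta_{n-1}\le 1/q_n.$$
Put
$$g_n=f^{q_n}-p_n,\qquad m_n(x)=|g_n(x)-x|,$$
so that $m_{-1}=1$. Let $\Delta_n(x)$ be the closed interval with endpoints $g_n^{-1}(x)$ and $g_n(x)$.

We use two classical theorems of Denjoy (see [3, Chapter I]): $f$ is topologically conjugate to the translation by $\rho$, and $|\log Dg_n|$ is at most the total variation of $\log Df$ on the circle. By the first, the following holds modulo $1$. For $0\le i<q_n$, the images under $f^i$ of the interval between $x$ and $g_{n-1}(x)$ do not overlap, and the intervals $f^i\Delta_{n-1}(x)$ cover the circle. Moreover, $g_n(x)\in\Delta_{n-1}(x)$.

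Since $\log Df$ is Lipschitz, it follows that, for $n\ge0$, $y\in\Delta_{n-1}(x)$, and $0\le i\le2q_n$,
$$m_{n-1}(y)\asymp m_{n-1}(x),\qquad Df^i(y)\asymp Df^i(x)\asymp\frac{m_{n-1}(f^ix)}{m_{n-1}(x)}. \tag{2.1}$$
Summing over $i$, and using the bound for $\log Dg_{n-1}$, we obtain
$$\sum_{i<q_n}Df^i\asymp\sum_{i<2q_n}Df^i\asymp\frac1{m_{n-1}},\qquad [x-cm_{n-1}(x),x+cm_{n-1}(x)]\subseteq\Delta_{n-1}(x). \tag{2.2}$$

The interval between $x$ and $g_{n-1}(x)$ contains two nonoverlapping intervals of lengths $m_{n+1}(x)$ and $m_n(g_{n-1}x)\asymp m_n(x)\ge c\,m_{n+1}(x)$. Hence $m_{n+1}\le(1-c)m_{n-1}$. Thus $\max m_n$ decays exponentially, at a rate that depends only on $K$.

### 2.2. Decay of the nonlinearity

The next lemma is essentially known; see Yoccoz [15] for $C^3$ maps and Khanin and Teplinsky [10] for a sharper form of the first estimate. We need uniform constants, so we include a proof, which adapts Yoccoz's argument.

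**Lemma 2.1.** *There is $\lambda=\lambda(K,\alpha)\in(0,1)$ such that, for all $n\ge0$,*
$$|\log Dg_n|\le C\lambda^n,\qquad |D^2g_n|\le C\lambda^n/m_{n-1}.$$

*Proof.* Write $q=q_n$, $m=m_{n-1}$, and $\ell=\max m\le1$. By mollifying $D\log Df$, we find a periodic $C^1$ function $\nu$ with $|\nu-D\log Df|\le C\ell^\alpha$ and $|D\nu|\le C\ell^{\alpha-1}$. For $0\le j\le2q$, set
$$N_j=\sum_{i<j}(\nu\circ f^i)\,Df^i.$$
By (2.1) and (2.2), $D\log Df^j=N_j+O(\ell^\alpha/m)$ and $\sum_{i<2q}(Df^i)^2\le C\ell/m^2$. Therefore
$$DN_j=\sum_{i<j}(D\nu\circ f^i)(Df^i)^2+\sum_{i<j}(N_{i+1}-N_i)\,D\log Df^i=\tfrac12N_j^2+O(\ell^\alpha/m^2),$$
where we used $2\sum_{i<j}(N_{i+1}-N_i)N_i=N_j^2-\sum_{i<j}(N_{i+1}-N_i)^2$.

Let $z$ be a minimum point of $m$. Evaluating the last formula at a maximum point of $|N_j|$ gives $\|D\log Df^j\|_\infty\le C\ell^{\alpha/2}/m(z)$ for $j\le2q$. Modulo $1$, every $x$ has the form $f^i(y)$ with $y\in\Delta_{n-1}(z)$ and $i<q$. For $j\le q$,
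$$D\log Df^j(x)\,Df^i(y)=D\log Df^{i+j}(y)-D\log Df^i(y),$$
and $Df^i(y)\asymp m(x)/m(z)$. Hence
$$|D\log Df^j(x)|\le C\ell^{\alpha/2}/m(x),\qquad 0\le j\le q. \tag{2.3}$$
In particular, $\log Df^j$ oscillates by at most $C\ell^{\alpha/2}$ on each interval $\Delta_{n-1}(x)$.

Now choose $w$ with $Dg_n(w)=1$, and write $x=f^i(y)$ modulo $1$ with $y\in\Delta_{n-1}(w)$ and $i<q$. Since $f$ and $g_n$ commute,
$$\log Dg_n(x)=\log Dg_n(y)+\log Df^i(g_ny)-\log Df^i(y)=O(\ell^{\alpha/2}).$$
The lemma follows from this, (2.3), and the exponential decay of $\ell$. ∎

### 2.3. Large partial quotients

**Definition 2.2.** An index $b\ge1$ is *large* for $\rho$ if $a_b\ge4\lambda^{-b/2}$. The index $0$ is always considered large.

If $n+1$ is not large, then Lemma 2.1 gives
$$|\log Dg_n^j|\le C\lambda^{n/2},\qquad 0\le j\le a_{n+1}. \tag{2.4}$$
For large indices, we need a lower bound on the width of the bottleneck. Put
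$$\gamma_n=\min_x\frac{m_n(x)}{m_{n-1}(x)},\qquad \varepsilon_n=\lambda^n+\frac1{a_{n+1}}.$$

**Lemma 2.3.** *For all $n\ge0$, we have $a_{n+1}^{-2}\le C\varepsilon_n\gamma_n$.*

*Proof.* Let $n$ be even, so that $g_n=\mathrm{id}+m_n$; the odd case is the mirror image. Fix $x$ and put
$$a=a_{n+1},\qquad \mu=m_{n-1}(x),\qquad \theta=m_n(x)/\mu,\qquad y_0=c\mu\min\{1,\sqrt{\theta/\lambda^n}\},$$
with $c$ as in (2.2). For $0\le y\le y_0$, Lemma 2.1 and the positivity of $m_n$ give
$$m_n(x+y)\le2m_n(x)-m_n(x-y)+C\lambda^ny^2/\mu\le C\theta\mu.$$
Since $(a+1)\beta_n>\beta_{n-1}$, we have $g_n^{a+1}(x)>g_{n-1}^{-1}(x)\ge x+y_0$. So the $g_n$-orbit of $x$ leaves $[x,x+y_0]$ within $a+1$ steps, each of length at most $C\theta\mu$. Thus $a\theta\ge c\min\{1,\sqrt{\theta/\lambda^n}\}$. This means that $\theta\ge c/a$ or $\theta\ge c/(a^2\lambda^n)$, and in both cases $a^{-2}\le C\varepsilon_n\theta$. ∎

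## 3. The speed of a family

A family in $\mathcal F(I,K,\alpha)$ can be extended to all $t\in\mathbb R$, at the cost of increasing $K$. Near an endpoint of $I$, say the left endpoint $0$, put
$$F(-s,x)=6F(s,x)-8F(2s,x)+3F(3s,x)$$
for small $s>0$. Then compose with a smooth function of $t$ that is the identity on $I$ and takes values in a small neighborhood of $I$. This procedure preserves $C^2$ regularity and $C^2$ convergence.

From now on, $F$ is of class $C^2$ and satisfies (1.1) on $\mathbb R\times\mathbb R$. We often write $f$ for $f_t$.

### 3.1. Definition and slow variation

Let $u_i=\partial_tf^i/Df^i$. For $N\ge1$, define the following functions of $(t,x)$:
$$\Phi_N=\sum_{i<N}Df^i,\qquad W_N=\sum_{i<N}\frac1{Df^i},\qquad U_N=\max_{i\le N}|u_i|,\qquad v_N=\Phi_NU_N+\sqrt{\Phi_NW_N}.$$
Set $V_N(t)=\max_xv_N(t,x)$. Then $V_N$ is nondecreasing in $N$, $V_1\le C$, and $v_N\ge N$ by the Cauchy–Schwarz inequality. The chain rule gives
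$$\Phi_{i+j}=\Phi_i+Df^i\,(\Phi_j\circ f^i),\qquad W_{i+j}=W_i+\frac{W_j\circ f^i}{Df^i},\qquad u_{i+j}=u_i+\frac{u_j\circ f^i}{Df^i}. \tag{3.1}$$

Let $B_N(t)$ be the open interval with center $t$ and radius $c_0/V_N(t)$. The small constant $c_0$ will be fixed in Lemma 3.2.

**Lemma 3.1.** *Let $c_0$ be sufficiently small. For $V=V_N(t)$, $s\in5B_N(t)$, and $0\le i\le N$, we have $V/2\le V_N(s)\le2V$ and*
$$Df_s^i\asymp Df_t^i,\qquad |\partial_s^jf_s^i|\le CV^j\,\frac{Df_t^i}{\Phi_N(t,\cdot)}\quad(j=1,2).$$
*The constants do not depend on $c_0$.*

*Proof.* Fix $x$ and drop the index $N$. Differentiate $f^{j+1}=F(t,f^j)$ and use $\partial_tf^j=u_j\,Df^j$. For $i\le N$, this gives
$$|\partial_t\log Df^i|\le C\sum_{j<i}(1+|\partial_tf^j|)\le C(N+\Phi U)\le Cv,$$
$$\frac{|\partial_t^2f^i|}{Df^i}\le C\sum_{j<i}\frac{1+|\partial_tf^j|^2}{Df^j}\le C(W+\Phi U^2)\le \frac{Cv^2}{\Phi}.$$
Hence $|\partial_t\log\Phi|+|\partial_t\log W|\le Cv$ and $|\partial_tu_i|\le Cv^2/\Phi$. So $v$ is locally Lipschitz in $t$, with $|\partial_tv|\le Cv^2$ almost everywhere. It follows that $1/v(\cdot,x)$, and therefore $1/V_N$, is $C$-Lipschitz. This proves the first assertion. The others follow from the two displayed estimates. ∎

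Let $\Omega=\{t:\rho(t)\notin\mathbb Q\}$. For $t\in\Omega$, the notation of Section 2 refers to $f_t$, and we put
$$\sigma_n(t)=\frac{V_{q_n}(t)}{q_n^2},\qquad J_n(t)=B_{q_n}(t).$$
The intervals $J_n(t)$ are nested and have radius at most $c_0/q_n$. By (2.2),
$$\Phi_{q_n}\asymp1/m_{n-1},\qquad U_{q_n}\le CV_{q_n}m_{n-1},\qquad W_{q_n}\le CV_{q_n}^2m_{n-1}. \tag{3.2}$$

**Lemma 3.2.** *If $c_0$ is sufficiently small, then, for $t\in\Omega$, $n\ge0$, and $s\in J_n(t)$,*
$$|\rho(s)-\rho(t)|\le\frac{\beta_{n-1}}{4q_n}\le\frac1{4q_n^2}.$$

*Proof.* Let $g=g_n$ and $\tilde g=f_s^{q_n}-p_n$. By Lemma 3.1 and (3.2), $|\tilde g-g|\le Cc_0m_{n-1}$. Recall that $Dg\le C$. For small $c_0$, induction on $j\le4$, together with (2.1) and (2.2), yields
$$|\tilde g^j(x)-g^j(x)|\le Cc_0m_{n-1}(x)\quad\text{ and }\quad\tilde g^j(x)\in\Delta_{n-1}(g^jx).$$
Thus $\tilde g^4$ lies between the two maps $g_{n-1}^{\pm1}\circ g^4$. Their rotation numbers are $4(q_n\rho(t)-p_n)\pm\beta_{n-1}$, and the claim follows. ∎

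We now fix $c_0$ and record two consequences. Since $(-1)^n(\rho(t)-p_n/q_n)=\beta_n/q_n$, the lemma applied with $n+1$ shows that
$$(-1)^n(\rho(s)-p_n/q_n)>0\quad\text{ for }s\in J_{n+1}(t). \tag{3.3}$$
If $\rho$ is differentiable at $t\in\Omega$, then difference quotients on $J_n(t)$ give
$$|\rho'(t)|\le C\liminf_{n\to\infty}\sigma_n(t). \tag{3.4}$$

### 3.2. Growth of the speed

The first lemma below uses the mechanism of Herman's linearization theorem [9]: moderate partial quotients keep the derivatives of the iterates under control.

**Lemma 3.3.** *Let $t\in\Omega$ and $0\le b\le n$. If no index in $(b,n]$ is large, then $\sigma_n(t)\le C\sigma_b(t)$.*

*Proof.* Every $0\le i\le q_n$ can be written as $i=j+\sum_{k=b}^{n-1}c_kq_k$ with $0\le c_k\le a_{k+1}$ and $0\le j\le q_b$. By (2.4), $Df^i\asymp Df^j$. Let $\mu=m_{b-1}$. Integrating between $x$ and $g_{b-1}(x)$ and using (2.1) for $f^j$, we get
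$$\mu(f^ix)\asymp Df^i(x)\,\mu(x),\qquad 0\le i\le q_n.$$
Now cut an orbit of length at most $q_n$ into at most $L=\lceil q_n/q_b\rceil$ blocks of length at most $q_b$. By (3.1) and (3.2),
$$\Phi_{q_n}\le CL/\mu,\qquad U_{q_n}\le CLV_{q_b}\,\mu,\qquad W_{q_n}\le CLV_{q_b}^2\,\mu.$$
Hence $V_{q_n}\le CL^2V_{q_b}$, and $L\le2q_n/q_b$. ∎

**Lemma 3.4.** *For $t\in\Omega$ and $n\ge0$,*
$$\sigma_{n+1}(t)\le\frac{C}{a_{n+1}q_n^2}\max_x\frac{|\partial_tf^{q_n}(x)|}{m_n(x)}+C\varepsilon_n^{1/2}\sigma_n(t).$$
*If $n=0$, the last term can be replaced by $Ca_1^{-1/2}$.*

*Proof.* Write $a=a_{n+1}$, $q=q_n$, and $V=V_q(t)$. Any $0\le i\le q_{n+1}$ equals $jq+k$ with $0\le j\le a$ and $0\le k\le q$. If $n=0$, we take $k=0$. By (3.1), and (2.1) at level $n+1$,
$$\frac{|u_i(x)|}{m_n(x)}\le C\sum_{l<j}\frac{|u_q|}{m_n}(f^{lq}x)+C\,\frac{|u_k|}{m_n}(f^{jq}x).$$
We have $|u_q|\asymp|\partial_tf^q|$, and $|u_k|\le CVm_n/\gamma_n$ by (3.2). Since $\Phi_{q_{n+1}}\asymp1/m_n$, it follows that
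$$\Phi_{q_{n+1}}U_{q_{n+1}}\le Ca\max_x\frac{|\partial_tf^q|}{m_n}+\frac{CV}{\gamma_n},$$
where the last term is absent for $n=0$. Similarly, $\sum_{i<q}1/m_{n-1}(f^ix)\asymp\Phi_qW_q(x)\le V^2$, so that
$$\Phi_{q_{n+1}}W_{q_{n+1}}(x)\le C\sum_{i<q_{n+1}}\frac1{m_n(f^ix)}\le\frac{CaV^2}{\gamma_n}.$$
Add the first bound to the square root of the second, and divide by $q_{n+1}^2\ge a^2q^2$. By Lemma 2.3, the two terms containing $\gamma_n$ contribute at most $C\varepsilon_n\sigma_n$ and $Ca^{-1/2}\varepsilon_n^{1/2}\sigma_n$, respectively. Since $\varepsilon_n\le2$ and $\sigma_0\le C$, the lemma follows. ∎

## 4. Proof of Theorem 1.1

### 4.1. A Glaeser inequality for minima

The following lemma extends to infima of functions the inequality of Glaeser [5] and the integrability estimate for square roots of Ghisi and Gobbino [4].

**Lemma 4.1.** *Let $J$ be an open interval of radius $R$ and let $A>0$. Let $(d_x)$ be a family of $C^2$ functions on $5J$ with $d_x''\le A^2$, and assume that $\gamma=\inf_xd_x$ satisfies $|\gamma|\le A^2R^2$. Then there is a function $\Psi$, vanishing outside $4J$, with $\Psi\ge1$ on $4J$ and*
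$$\int\Psi^r\le\frac{CR}{2-r},\qquad1\le r<2,$$
*that has the following property. If $t\in J$ is the center of an open interval $J'\subseteq4J$ on which $\gamma>0$, then*
$$\sqrt{\gamma(t)}\;\frac{|d_x'(t)|}{d_x(t)}\le A\,\Psi(s)\quad\text{ for all }x\text{ and all }s\in J'.$$

*Proof.* By scaling, we may assume that $A=1$ and $J=(-1,1)$. The function $\gamma(s)-s^2/2$ is concave and bounded on $5J$. So $\gamma$ is $C$-Lipschitz on $4J$, and $\omega=ds-\gamma''$ is a positive measure with $\omega(4J)\le C$.

Let $E$ be a component of $\{\gamma>0\}\cap4J$, and put $\delta(s)=\operatorname{dist}(s,\partial E)$. We claim that
$$\gamma(t)\le w_E\,\delta(t)\quad\text{ for }t\in E\cap J,\qquad\text{where }\sum_Ew_E\le C.$$
Suppose first that $\gamma$ vanishes at both ends of $E$. Then its one-sided derivative is nonnegative at the left end and nonpositive at the right end. Hence $|\gamma'|\le\omega(E)$ on $E$, and we take $w_E=\omega(E)$. There are at most two other components. For these we take $w_E=C$, since the endpoint nearest to $t$ either is a zero of $\gamma$ or has distance at least $3$ from $t$.

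Let $t\in E\cap J$ and $d=d_x$. For $0<h\le\delta(t)$,
$$0\le d(t\pm h)\le d(t)\pm hd'(t)+h^2/2.$$
The choice $h=\min\{\delta(t),\sqrt{d(t)}\}$ gives $|d'(t)|\le d(t)/\delta(t)+\frac32\sqrt{d(t)}$. Consequently,
$$\sqrt{\gamma(t)}\;\frac{|d'(t)|}{d(t)}\le\sqrt{\frac{w_E}{\delta(t)}}+\frac32.$$
Define $\Psi=\frac32+\sqrt{2w_E/\delta}$ on each $E$, and $\Psi=\frac32$ on the rest of $4J$. If $J'$ is as in the statement, then $J'\subseteq E$ and $\delta\le2\delta(t)$ on $J'$. This gives the pointwise bound. Finally,
$$\int_E\Big(\frac{w_E}{\delta}\Big)^{r/2}\le\frac{C}{2-r}\,w_E^{r/2}|E|^{1-r/2}\le\frac C{2-r}\,(w_E+|E|),$$
and we sum over $E$. ∎

### 4.2. The induction argument

Let $\Omega'\subseteq\Omega$ be bounded, and let $b_0$ be an index that is large for $\rho(t)$ whenever $t\in\Omega'$. One may always take $b_0=0$. For $b\ge b_0$, define
$$G_b=\sup\{\sigma_b(t)\mathbf 1_{J_b(t)}:\ t\in\Omega',\ b\text{ is large for }\rho(t)\},$$
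with $\sup\emptyset=0$. These functions are lower semicontinuous. Put $H_n=\max_{b_0\le b\le n}G_b$ and $H=\sup_nH_n$.

Let $t\in\Omega'$ and $n\ge b_0$, and let $b\le n$ be the last large index. Then $b\ge b_0$ and $J_n(t)\subseteq J_b(t)$, so Lemma 3.3 gives
$$\sigma_n(t)\le CG_b\le CH_n\quad\text{ on }J_n(t). \tag{4.1}$$

**Proposition 4.2.** *Let $1\le r<2$ and $C_r=\exp(C\log^2\frac3{2-r})$, with $C$ sufficiently large. Then*
$$\int H^r\le C_r\int G_{b_0}^r,\qquad\int G_b^r\le C_r\lambda^{b/4}\int G_{b_0}^r\quad(b>b_0).$$

*Proof.* It suffices to prove that, for $n\ge b_0$,
$$\int G_{n+1}^r\le\frac{C\lambda^{n/4}}{2-r}\int H_n^r. \tag{4.2}$$
Indeed, $H_{n+1}^r\le H_n^r+G_{n+1}^r$, and $\prod_{n\ge0}\big(1+\frac{C\lambda^{n/4}}{2-r}\big)\le C_r$.

Fix $n$. For a fraction $p/q$, let $S(p/q)$ be the set of $t\in\Omega'$ such that $n+1$ is large and $p_n/q_n=p/q$. By the Besicovitch covering theorem, $S(p/q)$ is covered with bounded multiplicity by countably many intervals $J_n(t_j)$ with $t_j\in S(p/q)$.

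The multiplicity stays bounded when we take all fractions together. To see this, note that $a_{n+1}\ge4$ and Lemma 3.2 give
$$|\rho(s)-p/q|<\frac1{2q^2}\quad\text{ for }s\in J_n(t_j).$$
If $\rho(s)$ satisfies this inequality for finitely many of the fractions, so does a nearby irrational number $\xi$. By Legendre's theorem, these fractions are convergents of $\xi$. Each has a continued fraction expansion of length $n$, and the two expansions of a rational number differ in length by one. So each is the convergent of $\xi$ of index $n-1$, $n$, or $n+1$, and there are at most three of them.

Now fix one interval $J=J_n(t_j)$, with its fraction $p/q$, and let $V=V_q(t_j)$. Consider the functions
$$d_x(s)=(-1)^n\,\Phi_q(t_j,x)\,\big(f_s^q(x)-x-p\big),\qquad s\in5J.$$
We have $|d_x(t_j)|\le C$ by (3.2). By Lemma 3.1, $|d_x'|\le CV$ and $|d_x''|\le CV^2$. So Lemma 4.1 applies with $A=CV$ and provides a function $\Psi_j$.

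Let $t\in J\cap S(p/q)$. By Lemma 3.1 and (3.2), $\Phi_q(t_j,\cdot)\asymp\Phi_q(t,\cdot)\asymp1/m_{n-1}$, where $m_{n-1}$ refers to $f_t$. Therefore $\gamma=\inf_xd_x$ satisfies
$$\gamma(t)\asymp\gamma_n,\qquad\text{and}\qquad\frac{|d_x'(t)|}{d_x(t)}=\frac{|\partial_tf_t^q(x)|}{m_n(x)}.$$
Furthermore, $\sigma_n(t)\asymp\sigma_n(t_j)$ and $J_{n+1}(t)\subseteq J_n(t)\subseteq3J$. By (3.3), $\gamma>0$ on $J_{n+1}(t)$.

Since $n+1$ is large, $\varepsilon_n\le C\lambda^{n/2}$. Lemma 2.3 then gives $1/a_{n+1}\le C\lambda^{n/4}\sqrt{\gamma(t)}$. Inserting this in Lemma 3.4 and applying Lemma 4.1, we obtain
$$\sigma_{n+1}(t)\le C\lambda^{n/4}\,\sigma_n(t_j)\,\Psi_j\quad\text{ on }J_{n+1}(t).$$
Let $j$ now run over the intervals of all the covers. Then
$$\int G_{n+1}^r\le C\lambda^{n/4}\sum_j\sigma_n(t_j)^r\int\Psi_j^r\le\frac{C\lambda^{n/4}}{2-r}\sum_j\sigma_n(t_j)^r\,|J_n(t_j)|.$$
By (4.1) and the bounded multiplicity, the last sum is at most $C\int H_n^r$. This proves (4.2). ∎

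### 4.3. End of the proof

Assume first that $F$ is $C^2$. Take $\Omega'=\Omega\cap I$ and $b_0=0$. Since $G_0\le C$ is supported in a fixed neighborhood of $I$, Proposition 4.2 gives $\int H^r\le C_r$.

Let $t_1<t_2$ in $I$. For each $t\in\Omega\cap(t_1,t_2)$, choose $n$ with $J_n(t)\subseteq(t_1,t_2)$. By Lemma 3.2 and (4.1),
$$|\rho(J_n(t))|\le\frac1{2q_n^2}=\frac{\sigma_n(t)\,|J_n(t)|}{4c_0}\le C\int_{J_n(t)}H.$$
Extract a countable subcover of $\Omega\cap(t_1,t_2)$ with bounded multiplicity. By the intermediate value theorem, the images of its intervals contain every irrational number strictly between $\rho(t_1)$ and $\rho(t_2)$. Hence
$$|\rho(t_2)-\rho(t_1)|\le C\int_{t_1}^{t_2}H.$$
So $\rho$ is absolutely continuous, and $|\rho'|\le CH$ almost everywhere. This is the required estimate.

If $F$ is only $C^{1,1}$, we extend it and mollify in $t$. The mollified families are $C^2$ and satisfy (1.1) with a uniform constant, and their rotation numbers converge uniformly to $\rho$. For $1<r<2$, the estimate passes to the limit by weak compactness in $L^r$. The case $r=1$ follows from the case $r=3/2$. ∎

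## 5. Proof of Theorem 1.2

It is enough to consider $1<r<2$. We have $\rho_k\to\rho$ uniformly. By Theorem 1.1, $\rho_k'\rightharpoonup\rho'$ weakly in $L^r(I)$, and the functions $|\rho_k'|^r$ are uniformly integrable. Since $L^r$ is uniformly convex, it suffices to show that
$$\limsup_{k\to\infty}\int_I|\rho_k'|^r\le\int_I|\rho'|^r. \tag{5.1}$$
We treat $I\cap\Omega$ and $I\setminus\Omega$ separately, where $\Omega$ refers to the limit family $F$. We will use repeatedly that the derivative of an absolutely continuous function vanishes almost everywhere on the set where the function is rational.

### Step 1. Irrational values

We need a formula of Brunovský [2]; see also [8, 5.3]. *If $h_t$ is a $C^1$ family of lifts and $h_{t_0}$ is an irrational translation, then the rotation number of $h_t$ is differentiable at $t_0$, with derivative $\int_0^1\partial_th_t|_{t=t_0}\,dx$.*

For $N\ge1$, let $\mathcal G_N$ be the set of irrational numbers with no large index greater than $N$.

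**Lemma 5.1.** *Let $t\in I\cap\Omega$. If $\rho_k(t)\in\mathcal G_N$ along a subsequence, then $\rho_k'(t)\to\rho'(t)$ along this subsequence.*

*Proof.* Each partial quotient of $\rho_k(t)$ eventually equals that of $\rho(t)$. In particular, $\rho(t)\in\mathcal G_N$.

Consider any of the maps involved, and put $\phi_n=\Phi_{q_n}/q_n$. For $n\ge N$, (2.4) gives $Df^{jq_n+i}=e^{O(\lambda^{n/2})}Df^i$ if $0\le j\le a_{n+1}$. Hence
$$\phi_{n+1}=e^{O(\lambda^{n/2})}\big((1-\theta_n)\phi_n+\theta_n\phi_{n-1}\big),\qquad\theta_n=\frac{q_{n-1}}{q_{n+1}}\le\frac12.$$
So the $\phi_n$ are bounded above and away from zero, and
$$\|\phi_{n+1}-\phi_n\|_\infty\le\tfrac12\|\phi_n-\phi_{n-1}\|_\infty+O(\lambda^{n/2}).$$
The constants here may depend on $N$ and $q_N$, but they are uniform in $k$. Thus $\phi_n$ converges to a continuous function $\phi>0$, uniformly in $x$ and $k$.

We have $\int_0^1\phi=1$ and
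$$(\phi\circ f)\,Df-\phi=\lim_{n\to\infty}\frac{Df^{q_n}-1}{q_n}=0.$$
So a primitive $h$ of $\phi$ conjugates $f_t$ to a translation. Brunovský's formula for the family $h\circ f_s\circ h^{-1}$ yields
$$\rho'(t)=\int_0^1\phi(f_t(x))\,\phi(x)\,\partial_tF(t,x)\,dx,$$
and likewise for $F_k$. For fixed $n$, the function $\phi_n$ associated with $F_k$ converges uniformly to the one associated with $F$. The same then holds for $\phi$, and the lemma follows. ∎

Apply Section 4.2 to $F_k$, with $b_0=0$ and all irrational parameters in $I$. By (3.4) and (4.1), we have $|\rho_k'|\le C\sup_{b>N}G_b$ almost everywhere on $I\cap\{\rho_k\notin\mathcal G_N\}$. Hence Proposition 4.2 gives
$$\int_{I\cap\{\rho_k\notin\mathcal G_N\}}|\rho_k'|^r\le C_r\lambda^{N/4},$$
uniformly in $k$. On the other hand, by Lemma 5.1, the positive part of $|\rho_k'|^r\mathbf 1_{\{\rho_k\in\mathcal G_N\}}-|\rho'|^r$ tends to zero almost everywhere on $I\cap\Omega$. By Vitali's convergence theorem, it tends to zero in $L^1(I\cap\Omega)$. Letting $N\to\infty$, we conclude that
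$$\limsup_{k\to\infty}\int_{I\cap\Omega}|\rho_k'|^r\le\int_I|\rho'|^r. \tag{5.2}$$

### Step 2. Rational values

**Proposition 5.2.** *For each fraction $p/q$, we have $\int_{I\cap\{\rho=p/q\}}|\rho_k'|\to0$ as $k\to\infty$.*

Replacing each lift $f$ by $f^q-p$, which only changes $K$, we may assume that $p/q=0$. By the symmetry $x\mapsto-x$, it suffices to consider $w_k=|\rho_k'|\mathbf 1_{\{\rho_k>0\}}$. Put
$$d(t,x)=F(t,x)-x,\qquad\gamma(t)=\min_xd(t,x),$$
and define $d^k,\gamma^k$ in the same way for $F_k$.

On $\{\rho=0\}$ we have $\gamma\le0$. At a point where $\gamma<0$, we have $w_k=0$ for large $k$. By uniform integrability, only $Z=I\cap\{\gamma=0\}$ remains to be considered. So let $w$ be a weak limit in $L^{3/2}$ of a subsequence of $(w_k)$. We must prove that $w=0$ almost everywhere on $Z$.

**Lemma 5.3.** *Almost every $t_0\in Z$ has the following properties.*

1. *$\gamma(t)=o(|t-t_0|^2)$ as $t\to t_0$.*
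2. *On $M=\{x:d(t_0,x)=0\}$, the gradient of $d$ at $(t_0,x)$ vanishes.*
3. *For every $\varepsilon>0$, there is a smooth periodic function $X$ such that $d_{tt}+2Xd_{tx}+X^2d_{xx}<\varepsilon$ on $\{t_0\}\times M$.*

*Proof.* The function $\gamma$ is semiconcave, so it has a second order Taylor expansion almost everywhere. At an accumulation point of $Z$, this expansion must vanish. This gives (1), and (2) follows from $d\ge\gamma$.

For $x\in M$, let $P_x(\xi)=(d_{tt}+2\xi d_{tx}+\xi^2d_{xx})(t_0,x)$. This polynomial is convex, because $x$ is a minimum point of $d(t_0,\cdot)$. Suppose that $\inf P_x>0$. Then there are two possibilities.

- The Hessian of $d$ at $(t_0,x)$ is positive definite. Then $(t_0,x)$ is a nondegenerate critical point of $d$, and there are only countably many of those.
- We have $d_{xx}=d_{tx}=0<d_{tt}$ at $(t_0,x)$. The set $\{d_t=0,\ d_{tt}>0\}$ is a countable union of $C^1$ graphs $t=\tau(x)$, with $\tau'=-d_{tx}/d_{tt}$. So $t_0$ is a critical value of one of the functions $\tau$. Such values form a null set, by Sard's theorem in one variable.

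Thus, for almost every $t_0\in Z$, we have $\inf P_x\le0$ for all $x\in M$. Near each point of $M$, a constant function $X$ then satisfies the inequality in (3). By convexity, these constants can be glued with a partition of unity. ∎

*Proof of Proposition 5.2.* Let $t_0$ be as in Lemma 5.3. We may also assume that $t_0$ is an interior point of $I$ and a Lebesgue point of $w$. We show that, for all small $\varepsilon>0$,
$$w(t_0)\le C\sqrt\varepsilon, \tag{5.3}$$
with $C$ independent of $\varepsilon$.

*Change of coordinates.* Take $X$ from Lemma 5.3. For $t$ near $t_0$, conjugate all the families by $\psi_t=\mathrm{id}+(t-t_0)X$. This does not affect the rotation numbers. The new displacement function of $F$ is
$$d(t,\psi_tx)\int_0^1D\psi_t^{-1}\big(\psi_tx+u\,d(t,\psi_tx)\big)\,du.$$
The integral is a $C^2$ function that equals $1$ for $t=t_0$. By Lemma 5.3, the new functions, which we again call $d$ and $\gamma$, therefore satisfy
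$$\gamma(t)=o(|t-t_0|^2),\qquad d_{tt}(t_0,\cdot)<\varepsilon\ \text{ on }M. \tag{5.4}$$

As $t\to t_0$, $\psi_t$ tends to the identity in $C^3$. So, near $t_0$, the bounds on the $x$-derivatives in (1.1) hold with a constant that depends only on $K$. The bounds on the $t$-derivatives depend on $X$, but we can restore them by substituting $t=t_0+\tau/L$ with $L$ large. This substitution replaces $w$ by $w/L$ and $\varepsilon$ by $\varepsilon/L^2$, so it leaves (5.3) unchanged. We may thus assume that $t_0=0$, that (5.4) holds, and that all the families lie in $\mathcal F([-1,1],K_1,\alpha)$ with $K_1=K_1(K)$. We apply Sections 2–4 with the constant $K_1$.

*The local estimate.* There are a neighborhood $U$ of $M$ and a number $\kappa>0$ such that, for small $|t|$ and large $k$,
$$d^k_{tt}\le\varepsilon\ \text{ on }U,\qquad d^k\ge\kappa\ \text{ outside }U.$$
Let $J=(-R,R)$, where $R$ is small in terms of $\varepsilon$ and $\kappa$. By (5.4), for all sufficiently large $k$,
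$$|\gamma^k|\le\varepsilon R^2<\kappa\quad\text{ on }5J.$$
In particular, $\gamma^k=\inf_{x\in U}d^k(\cdot,x)$ on $5J$. Lemma 4.1, applied to these functions with $A=\sqrt\varepsilon$, provides a function $\Psi$.

Fix such a $k$, and let $\Omega'$ be the set of $t\in J$ for which $\rho_k(t)$ is positive and irrational. For $t\in\Omega'$, the map $F_k(t,\cdot)$ has $a_0=0$ and $m_0=d^k(t,\cdot)$. By Lemma 2.3,
$$1/a_1\le C\sqrt{\gamma^k(t)}\le C\sqrt\varepsilon\,R.$$
Hence the index $1$ is large, and $J_1(t)\subseteq2J$. By (3.3), $\gamma^k>0$ on $J_1(t)$. Lemma 3.4 with $n=0$ gives
$$\sigma_1(t)\le C\sqrt{\gamma^k(t)}\,\max_x\frac{|d^k_t(t,x)|}{d^k(t,x)}+C\sqrt R.$$
The points $x\in U$ contribute at most $C\sqrt\varepsilon\,\Psi(s)$, for every $s\in J_1(t)$. The other points contribute at most $CR/\kappa$. For small $R$, we conclude that $G_1\le C\sqrt\varepsilon\,\Psi$.

Now use (3.4), (4.1), and Proposition 4.2 with $b_0=1$ and $r=3/2$:
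$$\int_Jw_k^{3/2}=\int_{\Omega'}|\rho_k'|^{3/2}\le C\int G_1^{3/2}\le C\varepsilon^{3/4}R.$$
By Hölder's inequality, $\int_Jw_k\le C\sqrt\varepsilon\,R$. Letting first $k\to\infty$ and then $R\to0$, we obtain (5.3). Thus $w(t_0)=0$. ∎

### Step 3. End of the proof

The set $I\setminus\Omega$ is a countable union of the level sets in Proposition 5.2. Hence $\rho_k'\to0$ in measure on $I\setminus\Omega$. By uniform integrability, $\int_{I\setminus\Omega}|\rho_k'|^r\to0$. Together with (5.2), this proves (5.1), and Theorem 1.2 follows. ∎

## 6. Proofs of Corollary 1.3 and Theorem 1.5

*Proof of Corollary 1.3.* Part (1) follows from Banach's formula $\int\#\rho^{-1}(\xi)\,d\xi=\int_I|\rho'|$. For (2), apply Chebyshev's inequality and Theorem 1.1 with $r=2-1/\log\Lambda$. For (3), absolute continuity and Hölder's inequality give
$$|A|\le\int_{\rho^{-1}(A)}|\rho'|\le\|\rho'\|_{L^r(I)}\,|\rho^{-1}(A)|^{1-1/r},$$
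and we take $r=(2+\varepsilon)/(1+\varepsilon)$. ∎

*Proof of Theorem 1.5.* The restrictions of the family to the segments parallel to a coordinate axis satisfy (1.1) with $\alpha=1$ and a common constant $K$. By Theorem 1.1, the continuous function $\rho$ is absolutely continuous on each segment, and the $L^r$ norms of its derivative on the segments are uniformly bounded. By Fubini's theorem, $\rho\in W^{1,r}(Q)$.

Let $F_k\to F$ in $C^3$. Then $\rho_k\to\rho$ uniformly. The integral of $|\partial_i\rho_k-\partial_i\rho|^r$ over a segment in the $i$-th direction tends to zero by Theorem 1.2, and it is uniformly bounded by Theorem 1.1. Dominated convergence in the remaining variables completes the proof. ∎

## 7. Optimality of the results

Given a function $e:I\to[0,\infty)$, let $f_t$ be the time-one map of
$$\dot x=e(t)+\sin^2\pi x.$$
This map is analytic in $(e,x)$, so the family is as regular as $e$. For $e>0$, one turn takes the time $\int_0^1(e+\sin^2\pi x)^{-1}dx=(e(1+e))^{-1/2}$. Hence
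$$\rho(t)=\sqrt{e(t)(1+e(t))}.$$

**Example 7.1.** Let $e(t)=t$ on $[0,1]$. The family is analytic and monotone, but $\rho'\notin L^2$. Moreover, $|\rho^{-1}([0,\delta])|\le\delta^2$, so the exponent in Corollary 1.3(3) cannot be lowered below $2$.

**Example 7.2.** For $j\ge2$, let $\ell_j=1/(j\log^2j)$ and $h_j=1/(j\log j)^2$. Let $e$ consist of rescaled copies of a fixed smooth bump, of heights $h_j$, placed on consecutive intervals of lengths $\ell_j$. Since $h_j/\ell_j^{1+\beta}\to0$, we have $e\in C^{1,\beta}$ for every $\beta<1$. But the total variation of $\rho$ is at least $\sum_j\sqrt{h_j}=\infty$.

**Example 7.3.** Let $e_k(t)=k^{-2}\sin^2kt$ on $[0,\pi]$. The corresponding families lie in a fixed set $\mathcal F(I,K,1)$. For every $\beta<1$, they converge in $C^{1,\beta}$ to a family with $\rho\equiv0$. Yet each $\rho_k$ has total variation at least $2$. So $C^2$ convergence cannot be replaced by $C^{1,\beta}$ convergence in Theorem 1.2.
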